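\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\calL}{\mathcal L}
\newcommand{\calH}{\mathcal H}
\newcommand{\calG}{\mathcal G}
\newcommand{\calE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb E}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Short range pair potentials at positive temperature:\\ crystallization in the Wulff shape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ classical particles in a box in $\R^d$, $d\ge2$, at a small temperature which stays fixed as $N\to\infty$. There is no reference lattice, and all elastic deformations and defects are admitted. For short range pair potentials which favour a single lattice, we show that the particles condense, with overwhelming probability, into one crystal close to a Wulff shape. The error tends to zero with the temperature, uniformly for large $N$. In the plane we also treat narrow radial wells with a small angular modulation of arbitrarily high symmetry. There the crystal selects one of several orientations and its shape is a regular hexagon.
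\end{abstract}

\section{Introduction}

When a dilute vapour is cooled, its atoms condense into a crystal bounded by flat facets. To derive this from interatomic forces, one has to explain both the local lattice structure and the overall shape. Au Yeung, Friesecke and Schmidt \cite{AFS} did so in the plane at zero temperature: re-scaled ground states of the sticky disc potential converge to a regular hexagon. The present paper treats the question at a fixed positive temperature, in every dimension $d\ge2$.

Fix a density $\rho>0$ and let $\Lambda=[0,L]^d$ with $L^d=N/\rho$. For an even pair potential $V$ and an inverse temperature $\beta$, the canonical Gibbs measure on $\Lambda^N$ is
\begin{equation}\label{gibbs}
 \mathbb P_{N,\beta}=\frac{1}{Z_{N,\beta}\,N!}\,e^{-\beta E}\,dx_1\cdots dx_N,\qquad E=\sum_{i\ne j}V(x_i-x_j).
\end{equation}
As in \cite{AFS}, the shape of a configuration $X$ is described by its empirical measure
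\[
 \mu_X=\frac1N\sum_{x\in X}\delta_{x/n},\qquad n=N^{1/d}.
\]
We use the norm $\|\mu\|=\sup\{\int f\,d\mu:|f|\le1,\ \operatorname{Lip}f\le1\}$. Local order is described as follows.

\medskip\noindent
{\bf Definition.} {\it A set $X$ is $\eta$-close to a lattice $\calL$ in $U\subset\R^d$ if $X\cap U=X'\cap U$ for some $X'=\{x+\tau+u(x):x\in\calL\}$ with $\tau\in\R^d$ and $|u(x)|<\eta$.}

\medskip
Our first result concerns the plane. Let $V_0:[0,\infty)\to\R\cup\{+\infty\}$ be a continuous well of half-width $s$. This means that $V_0(r)=+\infty$ exactly for $r\le1-s$, that $V_0(r)=0$ for $r\ge1+s$, that $V_0(r)>V_0(1)=-1$ for $r\ne1$, and that $V_0$ is differentiable at $1$. With $V_0^-=\max\{-V_0,0\}$, put in polar coordinates
\begin{equation}\label{clock}
 V(r,\theta)=V_0(r)+h\,V_0^-(r)\sin^2(3k\theta),\qquad 0<h\le1,\quad k\in\mathbb N.
\end{equation}
Let $\calL_q$, $q=1,\dots,k$, be the unit triangular lattice with a bond in the direction $q\pi/3k$. Let $\widehat W_q$ be the regular hexagon whose vertices are $3^{-1/2}$ times the six unit vectors of $\calL_q$. The density of $\calL_q$ is $\rho_*=2/\sqrt3$.

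\begin{theorem}[Emergence of the hexagon]\label{T1}
There is an absolute constant $s_0>0$ with the following property. Let $V$ be given by \eqref{clock} with $s\le s_0h/k$, and let $0<\rho<3/4$. For every $\delta>0$ there are $\beta_0,N_0,c>0$ such that for all $\beta\ge\beta_0$ and $N\ge N_0$, with probability at least $1-e^{-c\beta\sqrt N}$, there exist $q$ and $a\in\R^2$ for which
\begin{itemize}
\item[(i)] $\|\mu_X-\rho_*\chi_{a+\widehat W_q}\|\le\delta$,
\item[(ii)] $X$ is $\delta$-close to $\calL_q$ in $B_{1/\delta}(x)$ for all but $\delta N$ particles $x$.
\end{itemize}
\end{theorem}

The temperature threshold does not depend on $N$. The amplitude $h$ may be as small, and the symmetry order $6k$ as large, as one wishes, provided the well is narrow. The hexagon is not inherited from the modulation: its shape depends on neither $h$ nor $k$, and for $k\ge2$ it has less symmetry than $V$.

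Theorem \ref{T1} comes from a general result. Hypotheses (H1)--(H3), stated in Section \ref{S2}, say that $V$ has short range and that its local energy is minimized by lattices $\calL_1,\dots,\calL_k$ of density $\rho_*$. In Section \ref{S3} we associate to them convex Wulff shapes $\widehat W_q$ of volume $1/\rho_*$ and a surface energy $\sigma$. Condition (S) in that section says that single crystals are optimal at zero temperature. It holds automatically when $k=1$.

\begin{theorem}[Wulff shape at positive temperature]\label{T2}
Let $d\ge2$, assume (H1)--(H3) and (S), and let $\rho^{-1/d}>\max_q\operatorname{diam}\widehat W_q$. For every $\delta>0$ there are $\beta_0,N_0,c>0$ such that for all $\beta\ge\beta_0$ and $N\ge N_0$, with probability at least $1-e^{-c\beta n^{d-1}}$, statements (i) and (ii) above hold for some $q$ and $a\in\R^d$. Moreover $f=\lim_N N^{-1}\log Z_{N,\beta}$ exists and
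\begin{equation}\label{free}
 \bigl|\log Z_{N,\beta}-Nf+\beta\sigma n^{d-1}\bigr|\le\delta\beta n^{d-1}.
\end{equation}
\end{theorem}

In three dimensions this covers narrow radial wells with an arbitrarily weak modulation favouring one face-centred cubic (fcc) lattice. If the attraction is concentrated near the twelve bond vectors, the shape is the truncated octahedron.

Two questions are not settled here. Exactly radial potentials ($h=0$) are not covered; the proof needs finitely many favoured orientations, and $\beta_0$ depends on $h$ and $k$. Also, at fixed $\beta$ the shape is determined up to an error which vanishes as $\beta\to\infty$, and not exactly.

\medskip
Off-lattice results on crystal shapes have so far concerned zero temperature. They include \cite{HR,AFS,DF} for sticky discs and \cite{FKS,KZ} for polycrystals with rigid interactions; see \cite{CKL} for subsets of the fcc lattice. At positive temperature the Wulff construction is known for lattice spin systems \cite{DKS,Bo,CP}. In the continuum, phase transitions have been proved for special interactions \cite{Ru,LMP,DR,OA}, and the critical droplet of the Widom--Rowlinson fluid, a disc, has been analysed in the low temperature limit \cite{HJKP}. Surface free energies of atomic chains are studied in \cite{JKST}. Orientational order has been obtained in models with restricted defects or linearized elasticity \cite{HMR,BCHMR}. We know of no earlier theorem on the shape of an off-lattice crystal at fixed positive temperature.

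The zero temperature theory does not apply directly. Thermal motion raises the energy by an amount proportional to $N$, while the shape is decided at order $N^{(d-1)/d}$. The bulk free energy must therefore be cancelled exactly. The usual tool, a convergent cluster expansion, is unavailable because of phonons; in the plane one does not even expect positional order \cite{Ri}. We proceed as follows.

(1) Show that two nearly perfect pieces of the same lattice can be glued at arbitrarily small cost per unit area, whatever their relative translation.

(2) Define the pressure of each phase as a supremum over all finite regions, so that an upper bound holds by definition.

(3) Obtain a matching lower bound in any region by covering it with randomly stacked copies of a nearly optimal one.

(4) Extract contours from a configuration until what remains is nearly pure, and compare the energy of these contours with the zero temperature problem.

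(5) Construct a droplet with exactly $N$ particles.

Steps (2) and (4) follow the spirit of Pirogov--Sinai theory in Zahradn\'ik's version \cite{Za}. Step (3) combines Matheron's dead leaves model \cite{Ma} with the proof of Shearer's entropy inequality \cite{CGFS}. The cell formula and blow-up argument in Section \ref{S3} are standard \cite{AB,FM2}, and the angle counting in Section \ref{S7} is in the tradition of \cite{Ha,DF,FKS}.

\section{Atomistic energy}\label{S2}

We make three assumptions. A set $X\subset\R^d$ is called \emph{admissible} if its mutual distances exceed the number $\alpha>0$ in (H1).
\begin{itemize}
\item[(H1)] (hard core, finite range) $V:\R^d\to\R\cup\{+\infty\}$ is even and continuous, $V(x)=+\infty$ exactly for $|x|\le\alpha$, and $V(x)=0$ for $|x|\ge R$.
\item[(H2)] (ground states) There is $e_0\in\R$ such that the local energy
\[
 e(x,X)=e_0+\sum_{y\in X\setminus\{x\}}V(x-y)
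\]
is nonnegative for all admissible $X$ and $x\in X$. The nonempty admissible sets with $e(\cdot,X)\equiv0$ are exactly the translates of finitely many distinct Bravais lattices $\calL_1,\dots,\calL_k$, which have a common density $\rho_*$.
\item[(H3)] (elasticity) $V$ is differentiable at the nonzero points of these lattices.
\end{itemize}
Since $V$ is bounded below, deleting particles raises the local energy of each remaining particle by at most a constant. By (H2) and (H3), $\nabla V$ vanishes at nonzero lattice points, so
\begin{equation}\label{omega}
 \omega(t):=\sup\{|V(v+y)-V(v)|:\ v\in\textstyle\bigcup_q\calL_q\setminus\{0\},\ |y|\le t\}=o(t).
\end{equation}
We write
\[
 H(X;U)=\sum_{x\in X\cap U}e(x,X),\qquad H_U(X)=\sum_{x\in X:\,B_R(x)\subset U}e(x,X\cap U),
\]
and $H(X)=H(X;\R^d)=E+e_0\#X$. Note that $H_U(X)$ depends only on $X\cap U$.

\medskip\noindent
{\bf Examples.} For the potential \eqref{clock}, call a pair of particles at distance less than $1+s$ a \emph{bond}. Two bonds at one particle form an angle of at least $\pi/3-Cs$, so each particle has $\deg x\le6$ bonds. With $e_0=6$,
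\begin{equation}\label{clocke}
 e(x,X)\ge6-\deg x+h\sum_{\text{bonds at }x}\sin^2(3k\theta),
\end{equation}
where $\theta$ is the direction of the bond. If $e(x,X)=0$, there are six bonds of unit length with directions in $\frac{\pi}{3k}\Z$. As $ks$ is small, they form a regular hexagon. If this holds at all particles, $X$ contains a translate of some $\calL_q$, and the hard core leaves no room for other points. So (H1)--(H3) hold.

In $\R^3$, let $B$ consist of the twelve unit vectors of an fcc lattice. Let $g:S^2\to[0,1]$ be smooth and even with zero set $B$, and put
\begin{equation}\label{fcc}
 V(x)=V_0(|x|)+h\,V_0^-(|x|)\,g(x/|x|),\qquad 0<h\le1.
\end{equation}
For $s$ below an absolute constant, each particle has at most twelve bonds, by the kissing number theorem \cite{SW} and compactness. Hence (H1)--(H3) hold with $k=1$ and $e_0=12$, for every $h$.

\begin{lemma}[Local crystallization]\label{local}
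For all $r,\eta>0$ there are $r',\kappa>0$ such that the following holds. If $X$ is admissible and $H(X;B_{r'}(y))<\kappa$, then in $B_r(y)$ the set $X$ is empty or $\eta$-close to one of the $\calL_q$.
\end{lemma}
\begin{proof}
Otherwise there are counterexamples $X_j$ with $y=0$ and $H(X_j;B_j(0))<1/j$. A subsequence converges locally to a nonempty set. By continuity of $V$, the limit is admissible and has vanishing local energies. It is therefore a translate of some $\calL_q$, a contradiction.
\end{proof}

Given $m,\eta>0$, tile $\R^d$ by the cubes $m(j+[0,1)^d)$, $j\in\Z^d$, called \emph{cells}. A cell has \emph{type} $0$ if it contains no particle, and type $q\ge1$ if $X$ is $\eta$-close to $\calL_q$ in it. Some cells have no type. We fix $m_0$ large and $\eta_0$ small so that, for these parameters, no cell can have two types. The cells with parameters $m_0,\eta_0$ are called \emph{sites}, and $\Omega_q(X)$ is the union of the sites of type $q$.

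We only use $m\in m_0\mathbb N$ and $\eta\le\eta_0$. Then a cell of type $q$ lies in $\Omega_q(X)$, and for $q\ge1$ it contains $\rho_*m^d+O(m^{d-1})$ particles. Lemma \ref{local} shows that for every open cube $U$
\begin{gather}
 \sum_{q=0}^k\operatorname{Per}(\Omega_q(X);U)+\Bigl|U\setminus\bigcup_{q=0}^k\Omega_q(X)\Bigr|\le C\,H(X;U+B_C),\label{per}\\
 \#\{\text{cells without type meeting }U\}\le C_{m,\eta}\,H(X;U+B_{C_{m,\eta}}).\label{untyped}
\end{gather}

\section{Compactness and surface energy at zero temperature}\label{S3}

Let $T_j\to\infty$, let $X_j$ be admissible, and let $(A_0,\dots,A_k)$ be a partition of an open set $U$. We write $X_j/T_j\to(A_q)$ in $U$ if $\Omega_q(X_j)/T_j\to A_q$ in $L^1_{loc}(U)$ for all $q$.

Suppose in addition that $H(X_j;T_jU)\le CT_j^{d-1}$. By \eqref{untyped}, for every fixed $m$ and $\eta$ the re-scaled union of the cells of type $q$ also converges to $A_q$. As $m$ is arbitrary,
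\begin{equation}\label{weak}
 T_j^{-d}\sum_{x\in X_j}\delta_{x/T_j}\rightharpoonup\rho_*\chi_{A_1\cup\dots\cup A_k}\quad\text{in }U.
\end{equation}

For each unit vector $\nu$ fix an open unit cube $Q_\nu$ centred at $0$ with a face normal to $\nu$. Define
\begin{equation}\label{cellformula}
 \gamma_{qq'}(\nu)=\inf\ \liminf_jT_j^{1-d}H(X_j;T_jQ_\nu),
\end{equation}
where the infimum is over all sequences converging in $Q_\nu$ to the partition with $A_q=\{x\cdot\nu<0\}$ and $A_{q'}=\{x\cdot\nu>0\}$. For $q\ge1$ put $\gamma_q=\gamma_{q0}$. Then $1/C\le\gamma_q\le C$: the lower bound follows from \eqref{per}, the upper bound by testing with $\calL_q\cap\{x\cdot\nu<0\}$. Thus
\[
 W_q=\{x:x\cdot\nu\le\gamma_q(\nu)\text{ for all }\nu\}
\]
is a convex body, and its support function $\widehat\gamma_q$ is at most $\gamma_q$. Let $\widehat W_q$ be the dilate of $W_q$ of volume $1/\rho_*$, and let $\sigma_q=d|W_q|^{1/d}\rho_*^{-(d-1)/d}$.

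For a partition of $\R^d$ in which $A_1,\dots,A_k$ are bounded sets of finite perimeter, put
\[
 F=\sum_{q\ge1}\int_{\partial^*A_q\cap\partial^*A_0}\widehat\gamma_q(\nu_{A_q})\,d\calH^{d-1}
 +\gamma_*\sum_{1\le q<q'}\calH^{d-1}(\partial^*A_q\cap\partial^*A_{q'}).
\]
Here $\gamma_*$ is the infimum of $\gamma_{qq'}(\nu)$ over $\nu$ and distinct $q,q'\ge1$. For $k=1$ the last term is absent.

\begin{proposition}[Compactness and lower bound]\label{liminf}
Let $K$ be bounded, and let $X_j\subset T_jK$ be admissible with $H(X_j)\le CT_j^{d-1}$. Along a subsequence, $X_j/T_j$ converges in $\R^d$ to such a partition, and $\liminf_jT_j^{1-d}H(X_j)\ge F$.
\end{proposition}
\begin{proof}
Compactness follows from \eqref{per}. We may assume that the measures $T_j^{1-d}\sum_xe(x,X_j)\delta_{x/T_j}$ converge weakly to a measure $\lambda$. Let $\vartheta$ be the density of $\lambda$ with respect to $\calH^{d-1}$ on the interfaces.

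At almost every $x\in\partial^*A_q\cap\partial^*A_{q'}$, the blow-up of the partition consists of two half-spaces with normal $\nu=\nu_{A_q}(x)$, and $r^{1-d}\lambda(x+r\overline{Q_\nu})\to\vartheta(x)$; see \cite[Chapters 2--4]{AFP}. Take $r_i\to0$ and then $j_i$ sufficiently large, and translate $X_{j_i}$ so that a point of $m_0\Z^d$ nearest to $T_{j_i}x$ goes to the origin. This gives a competitor in \eqref{cellformula} with scales $r_iT_{j_i}$. Hence $\vartheta(x)\ge\gamma_{qq'}(\nu)$, and integration gives the claim.
\end{proof}

We can now state the remaining hypothesis.
\begin{itemize}
\item[(S)] (single crystals are optimal) All $\sigma_q$ have the same value $\sigma$. If $\rho_*|A_1\cup\dots\cup A_k|=1$, then $F\ge\sigma$, with equality only if one $A_q$ is a translate of $\widehat W_q$ up to a null set.
\end{itemize}
Wulff's theorem \cite{Ta,FM1} states that for sets $A$ of finite perimeter and finite positive volume
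\begin{equation}\label{wulff}
 \int_{\partial^*A}\widehat\gamma_q(\nu_A)\,d\calH^{d-1}\ge d\,|W_q|^{1/d}|A|^{(d-1)/d},
\end{equation}
with equality only for translated dilates of $W_q$. So (S) holds when $k=1$.

Let $\Lambda^+$ be the cube concentric with $\Lambda$ of twice its side. Proposition \ref{liminf} and \eqref{weak} give the following, by contradiction.

\begin{corollary}\label{stab}
Assume (S). For every $\delta>0$ there is $\delta'>0$ such that, for large $N$, every admissible $Y\subset\Lambda^+$ with $|\#Y-N|\le\delta'N$ satisfies $H(Y)\ge(\sigma-\delta)n^{d-1}$. If also $H(Y)\le(\sigma+\delta')n^{d-1}$, then for some $q\ge1$ and $a$
\[
 \|\mu_Y-\rho_*\chi_{a+\widehat W_q}\|\le\delta,\qquad\sum_{q'\ne0,q}|\Omega_{q'}(Y)|\le\delta N .
\]
\end{corollary}

\section{Gluing and coexistence of phases}\label{S4}

From now on $\eps>0$ is a small parameter. Constants $C$ are independent of $\eps$, $\beta$ and $N$. Constants $C_\eps$ may depend on $\eps$ and on objects chosen in terms of $\eps$, but never on $\beta$ or $N$. The same applies to the thresholds implicit in ``$\beta$ large'' and ``$N$ large''.

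By \eqref{omega} we can choose $w\ge1/\eps$ so large that $w\,\omega(C/w)\le\eps$, with $C$ as in the proof of Lemma \ref{glue}. We use cells with
\[
 \eta=1/w,\qquad m\in m_0\mathbb N,\quad m\ge w^2/\eps .
\]
A \emph{region} is a finite union $D$ of cells. We write $\#D$ for their number, and $\partial D$ for the cells of $D$ that share a face with a cell outside $D$.

Let $dX=\sum_j\frac1{j!}dx_1\cdots dx_j$ be the usual measure on finite sets. It factorizes over disjoint regions, and its total mass on $D$ is $e^{|D|}$. We use an activity $z$ in the range
\begin{equation}\label{zrange}
 e^{-4/\rho_*}\le z\le\beta^{2d}.
\end{equation}
For a region $U$ and a set of integers $J$, let $Z^\circ(U;J)$ be the integral of $z^{\#Y}e^{-\beta H(Y)}$ over admissible $Y\subset U$ with $\#Y\in J$ and $\operatorname{dist}(Y,U^c)\ge R$. Without restriction on $\#Y$ we write $Z^\circ(U)$.

Let $\pi$ be a partition of a region $U$ into regions $D_i$. We regard $U^c$ as one more piece, which is empty. The set $\Sigma$ of \emph{seams} consists of the faces between cells in different pieces. A \emph{patchwork} is a set $X\subset U$ such that each $X\cap D_i$ is admissible. Let $\Sigma'(X)$ be the set of seams whose two cells do not have a common type. Put
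\[
 H^\pi(X)=\sum_iH_{D_i}(X)+C_1m^{d-1}\bigl(\eps\,\#\Sigma+\#\Sigma'(X)\bigr).
\]

\begin{lemma}[Gluing]\label{glue}
For a suitable constant $C_1$ the following holds. Let $S$ be the closed $w$-neighbourhood of the seams in the maximum norm.

(i) For every patchwork $X$ there is an admissible $Y\subset U$ with $Y\setminus S=X\setminus S$, $\operatorname{dist}(Y,U^c)\ge R$ and $H(Y)\le H^\pi(X)$.

(ii) Let $J'$ contain all integers within $C\eps|U|$ of $J$. For large $\beta$ and $z$ as in \eqref{zrange},
\[
 \int_{\#X\in J}z^{\#X}e^{-\beta H^\pi(X)}dX\le Z^\circ(U;J').
\]
\end{lemma}
\begin{proof}
{\bf Step 1} (Construction). Delete all particles in $S$. As $w>R$, the remaining set is admissible, and the old local energy of each remaining particle occurs in $\sum_iH_{D_i}(X)$.

Consider a seam whose two cells have the same type $q\ge1$, say $[0,m]^{d-1}\times\{0\}$. In the upper and lower cell, $X$ agrees with $\{x+\tau^\pm+u^\pm(x):x\in\calL_q\}$, where $|u^\pm|<\eta$ and we may take $|\tau^\pm|\le C$. Let $\zeta(x)$ be $0$ for $x_d\le-w/2$, $1$ for $x_d\ge w/2$, and affine in between. Put
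\[
 X^*=\{x+\zeta(x)(\tau^++u^+(x))+(1-\zeta(x))(\tau^-+u^-(x)):x\in\calL_q\}.
\]
Differences of nearby points of $X^*$ are within $C/w$ of the corresponding lattice vectors. So $X^*$ is admissible and its local energies are at most $C\omega(C/w)$. This remains true if its points are moved by at most $\eta$. Moreover, $X^*$ agrees with $X$ in the two cells wherever $|x_d|>w$.

Insert the points of $X^*$ lying in the prism $[3w,m-3w]^{d-1}\times[-w,w]$, each moved arbitrarily by at most $\eta$ inside the prism. Do this for all such seams and call the result $Y$. Different prisms are at least $2w$ apart. All particles of $Y$ within distance $R$ of a prism therefore belong to its (moved) set $X^*$. So $Y$ is admissible, and it stays at distance at least $R$ from $U^c$.

{\bf Step 2} (Energy). Distances in this step are in the maximum norm. Only particles within $w+R$ of a seam are affected. For each seam, at most $Cw^2m^{d-2}\le C\eps m^{d-1}$ of them lie within $5w$ of its relative boundary, and each adds at most $C$ to the energy. The other affected particles lie in the two cells of the seam, and there are three cases.

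If both cells are empty, there are no such particles. If both have type $q\ge1$, these particles have the same $R$-neighbourhoods as in the moved set $X^*$, so their total energy is at most $Cwm^{d-1}\omega(C/w)\le C\eps m^{d-1}$. Otherwise they lie in the layers $w<|x_d|\le w+R$. Then there are at most $Cm^{d-1}$ of them, and each adds at most $C$. This proves (i).

{\bf Step 3} (Entropy). We have $|\#Y-\#X|\le Cwm^{d-1}\#U\le C\eps|U|$. Fix $X\setminus S$. The integral of $z^{\#(X\cap S)}$ over all possible $X\cap S$ is at most $\beta^{C_\eps\#\Sigma}$, because $S$ holds at most $C_\eps\#\Sigma$ particles.

For any one choice of $X\cap S$, each inserted particle ranges over its own set of volume at least $\eta^d/C$. So the integral of $z^{\#(Y\cap S)}$ over the resulting sets $Y\cap S$ is at least $\beta^{-C_\eps\#\Sigma}$. Apply this to a choice of $X\cap S$ which nearly minimizes $H^\pi$ subject to $\#X\in J$, and integrate over $X\setminus S$. For large $\beta$ we have $\beta^{C_\eps}\le e^{\beta\eps m^{d-1}}$, so the loss is absorbed by increasing $C_1$ by one.
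\end{proof}

We now define the pressures of the phases. Let $n_q(X,A)$ be the number of cells in $A$ which are not of type $q$. Put
\[
 b_q(X,D)=6dC_1m^{d-1}\bigl(\eps\,\#\partial D+n_q(X,\partial D)\bigr)
\]
and, integrating over admissible $X\subset D$,
\begin{equation}\label{pressure}
 Z_q(D)=\int_{n_q(X,D)\le\eps\#D}z^{\#X}e^{-\beta(H_D(X)+b_q(X,D))}dX,\qquad p_q=\sup_D\frac{\log Z_q(D)}{|D|}.
\end{equation}
The supremum is over all nonempty regions, of any shape.

\begin{lemma}[Coexistence]\label{coex}
For large $\beta$ there is $z$ in the range \eqref{zrange} such that $p_0=\max_{q\ge1}p_q$. The common value $p$ satisfies $0\le p\le C\log\beta$.
\end{lemma}
\begin{proof}
Since $\#X\le C|D|$, each $p_q$ is at most $C\log\beta$ and is Lipschitz in $\log z$. The empty configuration in large cubes gives $p_0\ge0$. For $q\ge1$, the configurations in \eqref{pressure} have $\#X\ge\rho_*|D|/2$. So $p_q\le-1$ at $z=e^{-4/\rho_*}$.

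At $z=\beta^{2d}$ we have $p_0\le C\eps\log\beta+1$. On the other hand, take a large cube $D$ and let each point of $\calL_1\cap D$ move by less than $1/\beta$ inside its cell. The local energies in $H_D$ are then at most $C/\beta$. This gives $p_1\ge\rho_*d\log\beta-C>p_0$. The intermediate value theorem concludes the proof.
\end{proof}

We fix this $z$, and an index $q_*\ge1$ with $p_{q_*}=p$. The next lemma shows that the pressure $p_q$ can be attained in an arbitrary region, with the cost of all interior seams already paid. Let $H^\pi_{int}$ denote $H^\pi$ without the terms from seams on the boundary of the region.

\begin{lemma}[Random covering]\label{leaves}
Let $A$ be a region and $0\le q\le k$. There are a random variable $O$ with finitely many values, a partition $\pi$ of $A$ determined by $O$, and a random patchwork $X$ with conditional density $f_O$, such that each cell of $A$ has type $q$ with probability at least $1-\eps$, and
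\[
 \EE\bigl[-\log f_O(X)+\#X\log z-\beta H^\pi_{int}(X)\bigr]\ge p_q|A|-1 .
\]
\end{lemma}
\begin{proof}
Choose $D$ with $\log Z_q(D)\ge(p_q-1/|A|)|D|$. Let $\xi$ be a random configuration whose density $f$ is the normalized integrand in \eqref{pressure}. With the entropy $\mathsf S(\xi)=-\EE\log f(\xi)$,
\begin{equation}\label{ident}
 \log Z_q(D)=\mathsf S(\xi)+\EE\bigl[\#\xi\log z-\beta H_D(\xi)-\beta b_q(\xi,D)\bigr].
\end{equation}
All entropies below are finite, since $f$ is bounded.

On each translate $D+t$, $t\in m\Z^d$, which meets $A$, put an independent translated copy of $\xi$. Let $O$ be an independent uniformly random ordering of these translates. Assign each cell of $A$ to the first translate that covers it. This defines $\pi$. On each piece, let $X$ be the restriction of the corresponding copy.

Each cell of $A$ occupies a uniformly distributed position in $D$, independently of the copies. This gives the claim on types. With $\lambda=\#A/\#D$, it also gives
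\[
 \EE\,\#X=\lambda\,\EE\,\#\xi,\qquad\EE\sum_iH_{D_i}(X)\le\lambda\,\EE H_D(\xi),
\]
where the inequality uses $e\ge0$.

Enumerate the cells of $D$, and let $\mathsf S_j$ be the conditional entropy of $\xi$ in the $j$-th cell given the earlier ones. Then $\sum_j\mathsf S_j=\mathsf S(\xi)$. Since conditioning reduces entropy, the restriction of $\xi$ to any set of cells has entropy at least the sum of their $\mathsf S_j$. Hence $-\EE\log f_O(X)\ge\lambda\,\mathsf S(\xi)$.

It remains to estimate the seams. Fix cells $a,a'$ of $A$ with a common face, and a cell $j$ of $D$. We bound the probability that $a$ occupies position $j$ and that $a'$ is assigned to another translate. If $j\in\partial D$, it is at most $1/\#D$.

If $j\notin\partial D$, a translate covering $a'$ but not $a$ must precede all those covering $a$. There are at most $\#\partial D$ such translates. This event is independent of the relative order of the translates covering $a$. So the probability is at most $\#\partial D/(\#D)^2$. Using $n_q(\xi,D)\le\eps\#D$ we obtain
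\[
 \EE\bigl[\mathbf 1_{\{\text{seam between }a,a'\}}(\eps+n_q(X,a))\bigr]\le\frac{\EE[\eps\#\partial D+n_q(\xi,\partial D)]+2\eps\#\partial D}{\#D}.
\]
Summing over the at most $2d\#A$ ordered pairs $(a,a')$ shows that the expected seam terms in $H^\pi_{int}$ are at most $\lambda\,\EE b_q(\xi,D)$. By \eqref{ident}, the expectation in the lemma is at least $\lambda\log Z_q(D)$.
\end{proof}

\section{Reduction to the zero temperature problem}\label{S5}

In this section $\Lambda$ is any axis-parallel cube, of side $L$. For admissible $X\subset\Lambda$, let $\calE(X)$ be the infimum of $H(Y)$ over all admissible $Y\subset\Lambda^+$ with the following property: in all but $C_2\eps(L/m)^d$ cells, $X$ and $Y$ have the same type or both have none. Thus $\calE(X)$ is the energy that remains when thermal disorder is removed from $X$. It depends only on the types of the cells, and $0\le\calE(X)\le H(X)$.

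\begin{proposition}[Upper bound]\label{upper}
There are constants $C_2,C_3$ and $L_0=L_0(\eps)$ such that for $L\ge L_0$ and large $\beta$, integrating over admissible $X\subset\Lambda$,
\[
 \int z^{\#X}\exp\bigl(-\beta H(X)+\beta(1-C_3\eps^{1/d})\calE(X)\bigr)dX\le\exp\bigl(pL^d+C\eps\beta L^{d-1}\bigr).
\]
\end{proposition}
\begin{proof}
{\bf Step 1} (Blocks). Group the cells into cubic \emph{blocks} of side $\ell\in3m\mathbb N$, where $\ell\ge m/\eps$ is large in terms of $\eps$. Put $L_0=14\ell$. Write $[G]$ for the number of blocks in a set $G$. Two blocks \emph{touch} if their closures meet. Let
\[
 \theta=c_0\eps^{(d-1)/d},\qquad\eps'=3^{-d}\eps/2,
\]
with a small constant $c_0$. Call a block $Q$ \emph{hot} if $H(X;Q)\ge\theta\ell^{d-1}$. Call it \emph{rough} if the concentric cube $5Q$ contains a hot block, and \emph{calm} otherwise.

Let $Q$ be calm. By \eqref{per} and the relative isoperimetric inequality, for large $\ell$ one set $\Omega_q(X)$ fills $3Q$ up to a volume $C\theta^{d/(d-1)}\ell^d$. We call $q$ the \emph{phase} of $Q$. Touching calm blocks have the same phase. By \eqref{untyped}, at most $C_\eps\ell^{d-1}$ cells of $Q$ have no type. So for small $c_0$ and large $\ell$, all but a fraction $\eps'$ of the cells of $Q$ have type $q$.

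A \emph{contour} $\Gamma$ is a component of the rough blocks, with respect to touching, together with the phases of the calm blocks touching it. Each block of $\Gamma$ is within two steps of a hot block of $\Gamma$, so
\begin{equation}\label{peierls}
 H(X;\Gamma)\ge5^{-d}\theta\ell^{d-1}[\Gamma].
\end{equation}

{\bf Step 2} (Closed families of contours). Let $\mathbf e_1,\dots,\mathbf e_k$ be the standard basis of $\Z^k$ and $\mathbf e_0=0$. Put $\phi=\mathbf e_q$ on calm blocks of phase $q$, and $\phi=0$ on rough blocks.

For a contour $\Gamma$, keep the increments of $\phi$ across the faces of blocks of $\Gamma$, and set all other increments to zero. The four blocks around a $(d-2)$-dimensional edge touch one another. So around such an edge the increments kept are either all those of $\phi$, or all zero. They are therefore the increments of a finitely supported function $\phi_\Gamma$, determined by $\Gamma$, and $\phi=\sum_\Gamma\phi_\Gamma$.

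We say that $\Gamma$ \emph{encloses} a block if every face-connected path from that block to infinity meets $\Gamma$. The function $\phi_\Gamma$ vanishes on blocks not enclosed by $\Gamma$. At most $C^j$ possible contours with $j$ blocks enclose a given block.

Let $\Gamma^+$ consist of $\Gamma$ and the blocks touching it. This set is face-connected and meets no other contour. So another contour $\Gamma'$ encloses all of $\Gamma^+$ or none of it. In the first case $\Gamma'$ encloses every block enclosed by $\Gamma$, and strictly more.

A family $\calG$ of contours of $X$ is \emph{closed} if it contains every contour enclosing one of its members. Let $G$ be the union of its members, and $\phi_\calG=\sum_{\Gamma\in\calG}\phi_\Gamma$. Then $\phi_\calG=\phi$ on $G^+$, and $\phi_\calG$ is constant on the face-connected components of the complement of $G$. So outside $G$ it takes values in $\{\mathbf e_0,\dots,\mathbf e_k\}$.

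Fix a cube $\Lambda'$ of blocks, of side at most $L+14\ell$, which contains the $6\ell$-neighbourhood of $\Lambda$. Let $A_q$ be the union of the blocks in $\Lambda'\setminus G$ where $\phi_\calG=\mathbf e_q$. These sets depend only on $\calG$. A block of $A_q$ is \emph{wrong} unless it is calm of phase $q$. We call $\calG$ \emph{final} for $X$ if, in each $A_q$, the fraction of wrong blocks is at most $\eps'$.

Every wrong block is enclosed by a contour outside $\calG$. Among these contours, take one that encloses the most blocks. Adding it to $\calG$ gives again a closed family.

{\bf Step 3} (Final families). Let $g(X)$ be the integrand in the proposition. Let $\mathcal X_\calG$ be the set of $X$ for which $\calG$ is a closed family of contours. We claim that
\begin{equation}\label{final}
 \int_{\mathcal X_\calG\cap\{\calG\text{ final}\}}g\,dX\le Me^{-\sqrt\beta\,[G]},\qquad M=\ell\exp\bigl(p|\Lambda'|+C\eps\beta L^{d-1}\bigr).
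\end{equation}

Call a cell of $A_q$ \emph{faulty} if it is not of type $q$. For $1\le t<\ell/3m$, let $G_t$ be $G$ enlarged by $t$ layers of cells. Each layer has at most $C[G](\ell/m)^{d-1}$ cells and lies in $G^+\setminus G$, where no block is wrong. By averaging, there is $t$ such that layers $t$ and $t+1$ together contain at most $C\eps[G](\ell/m)^{d-1}$ faulty cells. We fix $t$, at the price of the factor $\ell$ in $M$, and put $D_q=A_q\setminus G_t$.

The region $D_q$ contains the central third of every block of $A_q$. Since $\calG$ is final,
\begin{equation}\label{pure}
 n_q(X,D_q)\le2\eps'\#A_q\le\eps\#D_q .
\end{equation}
Different $D_q$ have no common face. A cell of $\partial D_q$ lies in layer $t+1$, or it is an empty cell of $D_0$ on the boundary of $\Lambda'$. Hence
\begin{equation}\label{pen}
 \sum_qb_q(X,D_q)\le C\eps\ell^{d-1}[G]+C\eps L^{d-1}.
\end{equation}

Now form a patchwork from $X\cap G_t$ and the sets $\calL_q\cap D_q$, $q\ge1$. Its seams lie between layers $t$ and $t+1$. A seam belongs to $\Sigma'$ only if its cell in layer $t$ is faulty. Lemma \ref{glue}(i) yields $Y\subset\Lambda'\subset\Lambda^+$ with
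\[
 H(Y)\le H(X;G_t)+C\eps\ell^{d-1}[G].
\]
The types of $X$ and $Y$ differ only in faulty cells of the $D_q$ and in cells touching a seam. By \eqref{pure} and $m/\ell\le\eps$, there are at most $C_2\eps(L/m)^d$ such cells. So $\calE(X)\le H(Y)$.

By \eqref{peierls} and the choice of $\theta$, we have $\eps\ell^{d-1}[G]\le C\eps^{1/d}H(X;G_t)$. Also $H(X)\ge H(X;G_t)+\sum_qH_{D_q}(X)$. Together with \eqref{pen}, this gives for large $C_3$
\[
 H(X)-(1-C_3\eps^{1/d})\calE(X)\ge\sum_q\bigl(H_{D_q}(X)+b_q(X,D_q)\bigr)+\eps\ell^{d-1}[G]-C\eps L^{d-1}.
\]
The integral now factorizes. By \eqref{pure} and \eqref{pressure}, the region $D_q$ contributes at most $Z_q(D_q)\le e^{p|D_q|}$. The region $G_t$ contributes at most $\beta^{C_\eps[G]}$. Since $p\ge0$, \eqref{final} follows for large $\beta$.

{\bf Step 4} (Summation). Put $\Psi(\calG)=e^{\sqrt\beta[G]}\int_{\mathcal X_\calG}g\,dX$. Let $\Psi^*<\infty$ be its maximum over the finitely many families. If $X\in\mathcal X_\calG$ and $\calG$ is not final, the end of Step 2 gives
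\[
 1\le\frac1{\eps'}\sum_{q:A_q\ne\emptyset}\frac1{[A_q]}\sum_{Q\subset A_q}\ \sum_{\Gamma\notin\calG\text{ enclosing }Q}\mathbf 1\{X\in\mathcal X_{\calG\cup\{\Gamma\}}\}.
\]
Multiplying by $g$, integrating and using \eqref{final}, we find for large $\beta$
\[
 \Psi(\calG)\le M+\frac{k+1}{\eps'}\sum_{j\ge1}C^je^{-\sqrt\beta j}\,\Psi^*\le M+\tfrac12\Psi^*.
\]
Hence $\int g\,dX=\Psi(\emptyset)\le2M$. Finally, $p(|\Lambda'|-L^d)+\log2\ell\le C_\eps L^{d-1}\log\beta\le\eps\beta L^{d-1}$ for large $\beta$.
\end{proof}

\section{Construction of a droplet and emergence of the Wulff shape}\label{S6}

We return to $L^d=N/\rho$ and the assumptions of Theorem \ref{T2}. Constants may now depend on $\rho$.

\begin{proposition}[Lower bound]\label{lower}
Let $0<\delta<1$. For all sufficiently small $\eps$, and large $\beta$ and $N$,
\[
 \int_{X\subset\Lambda,\ \#X=N}z^Ne^{-\beta H(X)}dX\ge\exp\bigl(pL^d-\beta(\sigma+\delta)n^{d-1}\bigr).
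\]
\end{proposition}
\begin{proof}
{\bf Step 1} (Restricting the particle number). Consider a random patchwork in a region $U$, given by $(O,\pi,f_O)$ as in Lemma \ref{leaves}. Put
\[
 \mathcal F=\EE\bigl[-\log f_O(X)+\#X\log z-\beta H^\pi(X)\bigr].
\]
Suppose that $\#X\in J$ with probability $\vartheta>0$. Given $O$, apply Jensen's inequality separately on this event and its complement, and then apply Lemma \ref{glue}(ii). Averaging over $O$ gives
\[
 \mathcal F\le\vartheta\log Z^\circ(U;J')+(1-\vartheta)\log Z^\circ(U)+\log2 .
\]
Consequently, if $\mathcal F\ge p|U|-\beta a$ and $\log Z^\circ(U)\le p|U|+\beta b$ with $a,b\ge0$, then
\begin{equation}\label{restrict}
 \log Z^\circ(U;J')\ge p|U|-\beta(a+b+1)/\vartheta .
\end{equation}

{\bf Step 2} (Cubes). Let $U$ be a cube of cells of side $r\ge L_0$, and let $q\in\{0,q_*\}$. Lemma \ref{leaves} and Proposition \ref{upper} give the hypotheses of \eqref{restrict} with $a,b\le Cr^{d-1}$. Put $\rho_0=0$ and $\rho_{q_*}=\rho_*$. Then $\EE|\#X-\rho_qr^d|\le C\eps r^d$. By Markov's inequality, \eqref{restrict} and the pigeonhole principle, there is an integer $N_q(r)$ with
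\begin{equation}\label{cubes}
 |N_q(r)-\rho_qr^d|\le C\eps r^d,\qquad\log Z^\circ(U;\{N_q(r)\})\ge pr^d-C\beta r^{d-1}.
\end{equation}

{\bf Step 3} (A polytope and its facets). Let $q=q_*$. This index may depend on $\beta$, but we make the following choices for all $q\ge1$ at once.

The body $W_q$ is the intersection of countably many half-spaces $\{x\cdot\nu\le\gamma_q(\nu)\}$. So it is a limit of polytopes $P_0$ bounded by finitely many of them. The facets $F_i$ of $P_0$ satisfy $\sum_i\gamma_q(\nu_i)\calH^{d-1}(F_i)=d|P_0|$. By scaling and translating, we find a polytope $P\subset(0,\rho^{-1/d})^d$, independent of $\eps$, with
\[
 \rho_*|P|=1,\qquad\sum_i\gamma_q(\nu_i)\calH^{d-1}(F_i)\le\sigma+\delta/2 .
\]
Shrink it about an interior point to a polytope $P'$ with $\rho_*|P'|=1-\sqrt\eps$.

Let $\nu$ be a facet normal. Take a sequence in \eqref{cellformula} with $H(X_j;T_jQ_\nu)\le(\gamma_q(\nu)+\eps)T_j^{d-1}$. Call a cell \emph{faulty} unless it has type $q$ and its centre lies in $\{x\cdot\nu<0\}$, or it has type $0$ and its centre lies in $\{x\cdot\nu\ge0\}$. There are $o(T_j^d)$ faulty cells in $(1-\eps/2)T_jQ_\nu$.

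For $1-2\eps\le t\le1-\eps$, let $K_t$ be the union of the cells centred in $tT_jQ_\nu$. A given cell belongs to $\partial K_t$ only for $t$ in an interval of length $Cm/T_j$. So we can fix $T=T_j\gg m/\eps$ and $K=K_t$ such that $\partial K$ has at most $\eps(T/m)^{d-1}$ faulty cells.

Now let the particles of $X_j\cap K$ move independently and uniformly within small neighbourhoods inside their cells. If these are small enough, each cell that has a type keeps it, and $H_K\le(\gamma_q(\nu)+2\eps)T^{d-1}$. We call $K$ with this random configuration a \emph{patch}. Its law does not depend on $\beta$ or $N$.

{\bf Step 4} (The droplet). We first set aside a reservoir. It consists of $2^{d+2}$ cubes of cells of side $r_i=2^im$ for each $i_0\le i\le i_1$, and one spare cube of side $C_\eps$. Here $i_0$ is minimal with $r_{i_0}\ge L_0$, and $i_1$ is minimal with $\rho_*r_{i_1}^d\ge\sqrt\eps N$. For small $\eps$ and large $N$ these cubes fit disjointly into a corner of $\Lambda$, away from $nP$. Their total volume is at most $C\sqrt\eps N$ and their total surface area is at most $C\eps^{1/4}n^{d-1}$.

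Let $U$ consist of the other cells contained in $\Lambda$. Configurations counted in $Z^\circ$ for disjoint regions do not interact. So $Z^\circ(U)$ times the product of $Z^\circ$ over the reservoir cubes is at most the integral in Proposition \ref{upper}. With \eqref{cubes} and $p\le C\log\beta$, this gives
\begin{equation}\label{Ubound}
 \log Z^\circ(U)\le p|U|+C\eps^{1/4}\beta n^{d-1}.
\end{equation}

Tile each facet of $nP'$ by translates of $T(Q_\nu\cap\nu^\perp)$, omitting tiles within a large fixed multiple of $T$ of the edges. On each tile place an independent patch, translated by the point of $m\Z^d$ nearest to the centre of the tile. The patches are disjoint. Let $A_q$ consist of the remaining cells of $U$ centred in $nP'$, and let $A_0$ be the rest of $U$. Fill $A_q$ and $A_0$ independently using Lemma \ref{leaves}.

The seams inside $A_q$ and $A_0$ are paid for by that lemma. The other seams are of three kinds.
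\begin{itemize}
\item Seams on the boundary of $U$. They have total area at most $Cn^{d-1}$, and each is in $\Sigma'$ with probability at most $\eps$.
\item Seams on the boundaries of the patches. They have total area at most $Cn^{d-1}$. Such a seam is in $\Sigma'$ only if its inner cell is faulty, or its outer cell does not have the intended type, or it is within $Cm$ of the facet. The expected area of these is at most $C\eps n^{d-1}$.
\item Seams between $A_q$ and $A_0$. They occur only where a facet is not covered, and have total area at most $C\eps n^{d-1}$ for large $N$.
\end{itemize}
Each patch contributes at least $-C_\eps-\beta(\gamma_q(\nu)+2\eps)T^{d-1}$ to $\mathcal F$, and $p|K|\le C_\eps\log\beta$. So for large $\beta$
\[
 \mathcal F\ge p|U|-\beta(\sigma+\delta/2+C\eps)n^{d-1}.
\]
Moreover $\EE|\#X-(1-\sqrt\eps)N|\le C\eps N$. Hence $\#X$ is within $\sqrt\eps N/8$ of $(1-\sqrt\eps)N$ with probability at least $1-C\sqrt\eps$. By \eqref{restrict}, \eqref{Ubound} and the pigeonhole principle, there is $N'$ with
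\[
 \tfrac34\sqrt\eps N\le N-N'\le\tfrac54\sqrt\eps N,\qquad
 \log Z^\circ(U;\{N'\})\ge p|U|-\beta(\sigma+\delta/2+C\eps^{1/4})n^{d-1}.
\]

{\bf Step 5} (Exactly $N$ particles). Give each reservoir cube of side $r_i$ the particle number $N_0(r_i)$. The number of particles still missing then lies in $[0,2\sqrt\eps N]$. Switching one such cube to $N_q(r_i)$ adds $\Delta_i$ particles, where $\frac12\rho_*r_i^d\le\Delta_i\le2\rho_*r_i^d$. Thus
\[
 2^{d+2}\Delta_{i_1}\ge2\sqrt\eps N,\qquad2^{d+2}\Delta_i\ge\Delta_{i+1}.
\]
Switching cubes greedily, from the largest to the smallest, therefore leaves fewer than $\Delta_{i_0}\le C_\eps$ particles missing. We put these, isolated from one another, into the spare cube. This gives a factor at least $e^{-C_\eps\beta}$.

Multiply all the factors, using \eqref{cubes}. The part of $\Lambda$ not accounted for has volume at most $C_\eps n^{d-1}$. So the logarithm of the product is at least $pL^d-\beta(\sigma+\delta/2+C\eps^{1/4})n^{d-1}$, which proves the proposition.
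\end{proof}

\noindent{\bf Proof of Theorem \ref{T2}.}
Let $\delta_1$ be a small multiple of $\delta$. Take $\delta'\le\delta_1$ from Corollary \ref{stab} applied with $\delta_1$. Choose $\eps$ small compared with $\delta'$, and so that Proposition \ref{lower} holds with $\delta'/4$. Let $\beta$ and $N$ be large.

Suppose that $\#X=N$ and $\calE(X)<(\sigma+\delta')n^{d-1}$. Let $Y$ be any competitor for $\calE(X)$ with energy below this bound. By \eqref{untyped}, $Y$ has at most $C_\eps n^{d-1}$ cells without type. So $X$ and $Y$ have a common type in all but $C\eps N/m^d$ cells. It follows that
\[
 |\#Y-N|\le C\eps N,\qquad\|\mu_X-\mu_Y\|\le C\eps .
\]
Corollary \ref{stab} now gives statement (i). It also shows that all but $C\delta_1N$ particles of $X$ lie in cells of type $q$. At most $C\eps N$ particles are within $w$ of a face of their cell, and $w=1/\eta\ge1/\delta$. This gives statement (ii).

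In \eqref{gibbs} we may replace $e^{-\beta E}$ by $z^Ne^{-\beta H}$. By Propositions \ref{upper} and \ref{lower}, the probability that $\calE(X)\ge(\sigma+\delta')n^{d-1}$ is at most
\[
 \exp\Bigl(\beta n^{d-1}\bigl[C\eps-(1-C_3\eps^{1/d})(\sigma+\delta')+\sigma+\delta'/4\bigr]\Bigr)\le e^{-\delta'\beta n^{d-1}/2}.
\]
Finally, the argument above and the first part of Corollary \ref{stab} show that $\calE(X)\ge(\sigma-\delta_1)n^{d-1}$ whenever $\#X=N$. The two propositions then give \eqref{free} with $f=p/\rho+\beta e_0-\log z$. \qed

\section{Identification of the shape}\label{S7}

We first compute $\gamma_q$ by a discrete divergence theorem. Write $V^-=\max\{-V,0\}$.

\begin{lemma}\label{calib}
Suppose that $V=-1$ on a symmetric set $B\subset\calL_q$ and $V=0$ on the rest of $\calL_q\setminus\{0\}$. Suppose that $V^-=\sum_{b\in B}v_b$ with continuous $v_b\ge0$ such that $v_b(b)=1$, $v_{-b}(-y)=v_b(y)$, and
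\begin{equation}\label{one}
 \sum_{y\in X}v_b(y-x)\le1\quad\text{for all admissible }X\text{ and }x\in X.
\end{equation}
Then $\gamma_q(\nu)=\rho_*\sum_{b\in B}(b\cdot\nu)_+$, and so $W_q=\rho_*\sum_{b\in B}[0,b]$.
\end{lemma}
\begin{proof}
The upper bound follows by counting the missing bonds of $\calL_q\cap\{x\cdot\nu<0\}$. For the lower bound, let $B'$ contain one vector from each pair $\pm b$, chosen with $b\cdot\nu\le0$. The function $u=\sum_{b\in B'}(v_b-v_{-b})$ is odd. By \eqref{one} and $e_0=\#B$,
\[
 \sum_yu(y-x)=2\sum_{b\in B'}\sum_yv_b(y-x)-\sum_yV^-(y-x)\le e(x,X).
\]
So for $\varphi\in C_c^\infty(Q_\nu)$ with $0\le\varphi\le1$,
\begin{align*}
 H(X;TQ_\nu)&\ge\frac12\sum_{x,y}\bigl(\varphi(x/T)-\varphi(y/T)\bigr)u(y-x)\\
 &=-\frac1{2T}\sum_x\nabla\varphi(x/T)\cdot\sum_y(y-x)u(y-x)+O(T^{d-2}).
\end{align*}
Take a sequence in \eqref{cellformula} with bounded re-scaled energy. For all but a vanishing fraction of the particles, the inner sum is arbitrarily close to $2\sum_{B'}b$. By \eqref{weak}, the right hand side divided by $T^{d-1}$ tends to $-\rho_*\sum_{B'}b\cdot\nu\int_{\nu^\perp}\varphi$. Now let $\varphi$ increase to $1$.
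\end{proof}

For the potential \eqref{fcc} with $h=1$, and $g=1$ outside small neighbourhoods of $B$, the function $V^-$ is a sum of twelve bumps. Their supports have diameter less than $\alpha$, so \eqref{one} holds. The Wulff shape is then the truncated octahedron, as for the lattice energy in \cite{CKL}.

\medskip
\noindent{\bf Proof of Theorem \ref{T1}.} We identify $\widehat W_q$ and verify (S). Put $\lambda=\pi/3k$. In this proof $C$ is an absolute constant, and $ks/h\le s_0$ is small.

{\bf Step 1} (Surface tension). Let $\chi$ be the continuous function on the circle which equals $1$ on $[3\lambda/4-\pi/3,\lambda/4]$, vanishes outside $[\lambda/4-\pi/3,3\lambda/4]$, and is affine on the two remaining arcs. Its rotations by multiples of $\pi/3$ sum to $1$. On the two arcs, $\sin^2(3k\theta)\ge1/2$. For the six unit vectors $b\in\calL_q$ put $v_b(y)=V^-(y)\chi(\arg y-\arg b)$.

We check \eqref{one}. The support of $\chi$ has length at most $\pi/2$, so at most two bonds contribute. The case of one bond is clear. Two bonds have angles $\theta_1<\theta_2$, relative to $b$, with $\theta_2-\theta_1\ge\pi/3-Cs$. Both are then within $Cs$ of the two arcs. Hence $\sin^2(3k\theta_i)\ge1/4$ and $\chi(\theta_1)+\chi(\theta_2)\le1+Cks$. The sum in \eqref{one} is at most $(1-h/4)(1+Cks)\le1$.

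By Lemma \ref{calib}, $\widehat W_q$ is the hexagon of the introduction. Its diameter is $2/\sqrt3$, and
\[
 2\le\gamma_q=\widehat\gamma_q\le4/\sqrt3,\qquad\sigma_q=4\sqrt3 .
\]

{\bf Step 2} (Grain boundaries). We show that $\gamma_*\ge0.9$ when $k\ge2$. Bonds do not cross, and the triangles formed by three bonds have disjoint interiors and angles within $Cs$ of $\pi/3$.

Call a side of a bond \emph{open} if no triangle is attached to it. Let $a,a'$ be the angles, on an open side, from the bond to the next bonds at its two endpoints (equal to $2\pi$ if there is no other bond). If $a+a'<\pi$, these next bonds end at two distinct particles. Their squared distance is
\[
 1-8\cos\tfrac{a+a'}2\,\sin\tfrac a2\,\sin\tfrac{a'}2+O(s),
\]
and it exceeds $(1-s)^2$. Hence in all cases $a+a'\ge\pi-Cs$.

Give an angle $a$ between consecutive bonds at $x$ the weight $(a-\pi/3)_+$ if $\deg x\le5$. If $\deg x=6$, then $a\le\pi/3+Cs$, and we give it weight zero. The weights at $x$ sum to at most $(6-\deg x)(\pi/3+Cs)$. Each open side has two angles of total weight at least $\pi/3-Cs$, and each angle belongs to two sides. So the number of open sides of any set of bonds is at most $(2+Cs)\sum(6-\deg x)$, summed over their endpoints.

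Fix distinct $q,q'\ge1$. Let $\psi$ be a $\pi/3$-periodic, $Ck$-Lipschitz function with values in $[-1,1]$ which is constant within $\lambda/4$ of each multiple of $\lambda$. Choose it equal to $1$ at the bond directions of $\calL_q$ and to $-1$ at those of $\calL_{q'}$. On each triangle let $\Psi$ be the value of $\psi$ at the direction of one of its edges. Put $\Psi=0$ elsewhere.

Across a bond with an open side, $\Psi$ jumps by at most $1$. Across a bond shared by two triangles it jumps by at most $Cks$, and only if $\sin^2(3k\theta)\ge1/4$ for that bond. By \eqref{clocke}, for every $U$,
\[
 |D\Psi|(U)\le(2+Cks/h)\,H(X;U+B_2).
\]
Along a sequence in \eqref{cellformula} with bounded re-scaled energy, $\Psi(T_j\,\cdot)$ converges in $L^1_{loc}(Q_\nu)$ to $-\operatorname{sign}(x\cdot\nu)$. Lower semicontinuity of the total variation gives $2\le(2+Cks/h)\gamma_{qq'}(\nu)$. This proves the claim for small $s_0$.

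{\bf Step 3} (Single crystals are optimal). For $k=1$ there is nothing more to prove, so let $k\ge2$. Let $A=A_1\cup\dots\cup A_k$ have area $1/\rho_*$, and put $t_q=\rho_*|A_q|$. Relabel so that $t_1$ is largest, and call $A_2,\dots,A_k$ the minor grains.

Let $I_0$ and $I_1$ be the lengths of the interfaces of the minor grains with $A_0$ and with $A_1$. Let $I_2$ be the length of the interfaces between minor grains. Let $P_1$ be the perimeter with density $\gamma_1/2\in[1,2/\sqrt3]$, and let $P_{10}$ be the part of $P_1(A_1)$ along $A_0$. Then
\begin{gather*}
 F/2\ge P_{10}+I_0+0.45(I_1+I_2),\\
 P_{10}\ge\tfrac34\bigl(P_1(A)-\tfrac2{\sqrt3}I_0\bigr)+\tfrac14\bigl(P_1(A_1)-\tfrac2{\sqrt3}I_1\bigr).
\end{gather*}
Since $I_0+I_1+2I_2=\sum_{q\ge2}\operatorname{Per}(A_q)$, we obtain
\[
 F/2\ge\tfrac34P_1(A)+\tfrac14P_1(A_1)+0.133\sum_{q\ge2}\operatorname{Per}(A_q).
\]
By \eqref{wulff}, $P_1(A)\ge2\sqrt3$ and $P_1(A_1)\ge2\sqrt{3t_1}$. The isoperimetric inequality gives $\operatorname{Per}(A_q)\ge0.95\cdot2\sqrt{3t_q}$. Also
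\[
 \sum_{q\ge2}\sqrt{t_q}\ge\frac{1-t_1}{\sqrt{t_1}}\ge2(1-\sqrt{t_1}).
\]
As $0.133\cdot0.95\cdot2=0.2527$, it follows that
\[
 \frac F{4\sqrt3}\ge1+0.0027\,(1-\sqrt{t_1}).
\]
So $F\ge4\sqrt3$. Equality forces $t_1=1$, and then $A_1$ is a translate of $\widehat W_1$ by Wulff's theorem. This is (S). The condition on $\rho$ in Theorem \ref{T2} reads $\rho<3/4$, and Theorem \ref{T1} follows. \qed

\end{document}
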